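\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{exemple*}{Example}
\newtheorem*{keywords}{Keywords}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\Res}{{\rm Res}}

\begin{document}
\title{Differential characters of singular foliations\\
and the Baum-Bott rationality conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baum and Bott conjectured in 1972 that the residues of a singular holomorphic
foliation of codimension $q$ are rational in all degrees greater than $q+1$.
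This is proved here for $q=1$, and disproved for every $q\geq2$ in every
dimension $n\geq q+2$.

The counterexamples are foliations of projective manifolds. One of them lives on
a fourfold and has residue $-8-6\sqrt2$, and every number field is generated by
a residue of degree $q+2$. The proof in codimension one uses the total Chern
class with values in differential characters, and a reciprocity law for formal
separatrices.
\begin{keywords} differential characters, Chern-Simons transgression,
holomorphic foliations, Baum-Bott residues.
\end{keywords}
\noindent{\textbf{AMS-classification:}} Primary: 32S65, 57R20, secondary:
53C08, 57R32, 37F75.
\end{abstract}

\section{Introduction:}
The total Chern class of a vector bundle with connection lifts to the
differential characters of Cheeger and Simons \cite{CheegerSimons}. Berthomieu
\cite{Berthomieu} extended this lift to a morphism on smooth $K$-theory, and
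Bunke \cite{Bunke} then gave a construction which is independent of the model
and covers odd degrees. When a Chern form vanishes, the lift becomes a cohomology
class with coefficients in $\C/\Z$. Flat bundles and normal bundles of foliations
are the two classical sources of such classes, and both belong to Karoubi's
multiplicative $K$-theory \cite{Karoubi}.

Except in the lowest degree, these classes are constant under deformation
\cite{CheegerSimons}, \cite{Heitsch}, and one wants to know whether this
rigidity comes from rationality. For flat bundles on projective manifolds it
does, by Reznikov's theorem \cite{Reznikov}, which Iyer and Simpson
\cite{IyerSimpson} have extended to Deligne's canonical extensions for unipotent
monodromy. For foliations, Baum and Bott put the question as follows.

\begin{conjecture*}[\cite{BaumBott}]
Let $\xi$ be a singular holomorphic foliation of codimension $q$ on a complex
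manifold of dimension $n$, and $Z$ a compact connected component of its singular
set. Let $\varphi\in\Q[c_1,\dots,c_n]$ be homogeneous of degree $l$, with
$\deg c_i=i$ and $q+1<l\leq n$. Then the residue
$\Res_\varphi(\xi,Z)\in H_{2n-2l}(Z,\C)$ is a rational class.
\end{conjecture*}

Their evidence was the rigidity of the residues in this range. Suwa \cite{Suwa}
obtained rationality for monomials containing some $c_i$ with $i>q$, when the
foliation is locally defined by $q$ one-forms. Sert\"oz \cite{Sertoz} and
Brasselet and Suwa \cite{BrasseletSuwa} compared the residues with those of the
Nash modification, and Cenkl \cite{Cenkl} studied formulas for higher residues.
To my knowledge the conjecture has remained open in every codimension.

This paper decides it for every pair $(n,q)$. It is \emph{true in codimension
one} (theorem \ref{codimone}). It is \emph{false whenever $2\leq q\leq n-2$}:
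theorem \ref{counter} gives a projective counterexample in each degree
$q+2\leq l\leq\min(n,2q)$, with $\varphi=c_1^l$. The residues of these examples
are computed in closed form in theorem \ref{formula}. They need not be real, and
they generate arbitrary number fields (theorem \ref{fields}).

One point is left open. Rationality always holds for $l>3q$, and for
$\varphi=c_1^l$ as soon as $l\geq2q+2$ (proposition \ref{formal}), but when
$q\geq2$ I do not know what happens in general in the degrees $2q<l\leq3q$.

Several ideas are borrowed. The computation of \S\ref{computation} follows
Bott's localisation argument \cite{Bott}. Split bundles over a product of
elliptic curves were used by Cutkosky \cite{Cutkosky} to produce irrational
numbers in the theory of divisors. The indices of \S\ref{symbols} are those of
Camacho and Sad \cite{CamachoSad}, in the form given by Khanedani and Suwa
\cite{KhanedaniSuwa}, and \S\ref{reciprocity} depends on Cano's reduction of
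singularities in dimension three \cite{Cano}.

\section{Residues and differential characters:}
\subsection{Basic connections:}
Let $M$ be a complex manifold of dimension $n$. A foliation of codimension $q$ is
a coherent subsheaf $\xi\subset TM$, closed under the bracket, such that
$Q=TM/\xi$ is torsion free of rank $q$. (These are the full integrable subsheaves
of \cite{BaumBott}.) The singular set $S$ is the set where $Q$ is not locally
free, and $\nu$ denotes the bundle $Q\vert_{M\setminus S}$.

On $M\setminus S$, let $\cI$ be the ideal of smooth forms generated by the
$(1,0)$-forms which vanish on $\xi$. Then $\cI^{q+1}=0$. Consider a vector bundle
with a flat partial connection along $\xi\oplus T^{0,1}M$, for instance $\nu$
with the one given by the Lie bracket. A connection which extends it is called
\emph{basic}. The curvature of a basic connection and the difference of two basic
connections have their coefficients in $\cI$. So if $\varphi$ has degree $l$ and
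$\nabla_{\!0}$, $\nabla_{\!1}$ are basic, the Chern-Weil forms and the
transgression form along the affine path satisfy
\begin{equation}\label{bott}
\varphi(\nabla_{\!0}),\ \varphi(\nabla_{\!1}),\
\widetilde\varphi(\nabla_{\!0},\nabla_{\!1})\ \in\ \cI^l.
\end{equation}
They vanish if $l>q$.

\subsection{Baum-Bott residues:}
Let $Z$ be a compact component of $S$, and $U$ a small regular neighbourhood of
$Z$. The groups $H^k(U,U\setminus Z)$ and $H_{2n-k}(Z)$ will be identified. On
$U$, the sheaf $Q$ has a finite resolution $E_\bullet$ by real analytic vector
bundles. Choose a compact neighbourhood $\Sigma$ of $Z$, and connections
$\nabla_{\!i}$ on the $E_i$ such that, outside $\Sigma$, the exact sequence
$E_\bullet\to\nu$ respects these connections and some basic connection on $\nu$.
Evaluate $\varphi$ on the components of
$\prod_ic_{\rm tot}(\nabla_{\!i})^{(-1)^i}$. If $l>q$, the resulting form
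vanishes outside $\Sigma$. Its class is $\Res_\varphi(\xi,Z)$, and it does not
depend on the choices \cite{BaumBott}.

\subsection{Residues modulo $\Q$:}\label{modQ}
Let $\check c_{\rm tot}(E,\nabla)$ be the total Chern class, with values in
differential characters, of a bundle with an arbitrary complex connection
(\cite{CheegerSimons} \S\S1, 2 and 4, \cite{Berthomieu} \S4). Its values will be
reduced modulo $\Q$. The following properties are used.
\begin{itemize}
\item[(i)] The value of a character on a boundary $\partial c$ is the integral of
its curvature over $c$, modulo $\Q$. Characters with zero curvature are
cohomology classes with coefficients in $\C/\Q$.
\item[(ii)] $\check c_{\rm tot}$ is natural, its curvature is the total Chern
form, and its components above the rank vanish. A change of connection adds the
transgression form. It is multiplicative in exact sequences which respect the
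connections.
\item[(iii)] If $f$ has zero curvature, the product $f*g$ is, up to sign, the cup
product of $f$ with the rational cohomology class of $g$.
\end{itemize}
Let $\varphi$ have rational coefficients and degree $l>q$. By \eqref{bott},
evaluating $\varphi$ on $\check c_{\rm tot}(\nu,\nabla)$ with $\nabla$ basic
gives a class
\[\check\varphi(\xi)\in H^{2l-1}(M\setminus S,\C/\Q)\]
which does not depend on $\nabla$. Denote by $\partial$ the connecting map of the
pair $(U,U\setminus Z)$.

\begin{lemma}\label{boundary}
The reduction of $\Res_\varphi(\xi,Z)$ modulo $\Q$ is
$\partial\check\varphi(\xi)$.
\end{lemma}
\begin{proof}
Let $c$ be a relative cycle, and choose $\Sigma$ disjoint from $\partial c$.
Evaluate $\varphi$ on $\prod_i\check c_{\rm tot}(E_i,\nabla_{\!i})^{(-1)^i}$.
This gives a character on $U$ whose curvature represents the residue. By (ii) it
agrees with $\check\varphi(\xi)$ outside $\Sigma$. Now apply (i) to $c$.
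\end{proof}

\begin{proposition}\label{formal}
A monomial in the Chern classes has a rational residue if it contains some $c_i$
with $i>q$, or if it is a product of two monomials of degrees greater than $q$.
This covers all monomials of degree $l>3q$, and $c_1^l$ for $l\geq2q+2$.
\end{proposition}
\begin{proof}
In the first case, which is the one considered in \cite{Suwa},
$\check c_i(\nu,\nabla)=0$. In the second case both factors have zero curvature,
hence zero rational class, so their product vanishes by (iii). Lemma
\ref{boundary} applies in both cases. Finally, in a monomial in $c_1,\dots,c_q$
of degree $l>3q$, the shortest initial product of degree greater than $q$ has
degree at most $2q$. The remaining factor then has degree greater than $q$.
\end{proof}

\section{Irrational residues:}
\subsection{Foliations on split bundles over tori:}
Let $B=\C^g/\Lambda$ be a complex torus. Let $L_1$ and $L_2$ be hermitian
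holomorphic line bundles on $B$ whose Chern forms $x_1$ and $x_2$ have constant
coefficients. Suppose given $\lambda\in\C\setminus\{0,1\}$ and a subspace
$F\subset\C^g$ of codimension $r$, viewed as a space of constant holomorphic
vector fields, such that
\begin{equation}\label{condition}
\iota_W(x_2-\lambda x_1)=0\qquad\text{for all }W\in F.
\end{equation}
The form $x_2-\lambda x_1$ then lies in the ideal generated by $r$ one-forms, so
\begin{equation}\label{nilpotent}
(x_2-\lambda x_1)^{r+1}=0.
\end{equation}
Put $\lambda_1=1$ and $\lambda_2=\lambda$. Let $p\colon V\to B$ be the total
space of $L_1\oplus L_2$, let $Z$ be its zero section, and let
$X=\sum_j\lambda_jz_j\,\partial/\partial z_j$, where $z_j$ is a linear fibre
coordinate on $L_j$.

\begin{lemma}\label{foliation}
$X$ and the horizontal lifts of the elements of $F$, for the Chern connections,
span a foliation $\xi$ of codimension $q=r+1$ on $V$, with singular set $Z$. It
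extends to the bundle of projective planes $M\supset V$, where its singular set
consists of three disjoint sections.
\end{lemma}
\begin{proof}
Write $x_j=\frac i{2\pi}\partial\overline\partial h_j$, with $h_j$ a hermitian
form on $\C^g$. Locally $L_j$ has a holomorphic frame of squared norm $e^{-h_j}$.
In these frames the horizontal lift of $W$ is
$W+\sum_j(Wh_j)z_j\,\partial/\partial z_j$. The functions $Wh_j$ are antilinear,
and \eqref{condition} says that $Wh_2=\lambda Wh_1$. So the lift is $W+(Wh_1)X$.
Thus $\xi$ is locally spanned by the commuting holomorphic vector fields $X$ and
$W\in F$. The same description holds on $M$. The sheaf $\xi$ is locally free, and
it is a subbundle away from the zeros of $X$. These form three sections, which
have codimension two, so $TM/\xi$ is torsion free.
\end{proof}

\subsection{Computation of the residue:}\label{computation}
Let $\varphi$ have degree $l>q$. Evaluate it on a bundle of rank two with Chern
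roots $t_1$, $t_2$, and write
$\varphi(t_1,t_2)=a(t_1^l+t_2^l)+t_1t_2R(t_1,t_2)$. Define a homogeneous
polynomial of degree $l-2$ by
\[G(t_1,t_2)=R(t_1,t_2)+a(l-1)\left(\int_0^\lambda(t_2-tt_1)^{l-2}dt+
\int_0^{1/\lambda}(t_1-tt_2)^{l-2}dt\right).\]
Computing the two integrals gives the identity
\begin{equation}\label{division}
\varphi(t_1,t_2)=t_1t_2\,G(t_1,t_2)+a\,t_2(t_2-\lambda t_1)^{l-1}
+a\,t_1(t_1-t_2/\lambda)^{l-1}.
\end{equation}

\begin{theorem}\label{formula}
$\Res_\varphi(\xi,Z)=G(x_1,x_2)\cap[Z]$.
\end{theorem}
\begin{proof}
Let $P=p^*L_1\oplus p^*L_2$ be the vertical tangent bundle. On $V\setminus Z$,
the brackets with the local fields $X$ and $W$ of lemma \ref{foliation} define a
flat partial connection on $P$. It is well defined, because a change of frames
adds to $W$ the product of $X$ by a function on $B$. The section $X$ is parallel
for it, and it induces the partial connection of $P/\C X\subset\nu$. Two
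connections on $P$ will be compared. Both are defined on all of $V$, and both are
basic outside a compact neighbourhood $\Sigma$ of $Z$.

The first one, $\nabla$, is chosen so that $X$ is parallel outside $\Sigma$. This
is possible because the covariant derivative of $X$ for any basic connection has
coefficients in $\cI$. I claim that $\varphi(\nabla)$ represents the residue. Use
the resolution $\xi\to TV$. The horizontal lifts give smooth splittings
$\xi=\C\oplus F$ and $TV=P\oplus F\oplus F'$, where $F'$ is a complement of $F$
in $\C^g$. The partial connection of $\nu=P/\C X\oplus F'$ is triangular, and
trivial on the quotient $F'$. So $TV$ has a triangular connection with diagonal
$(\nabla,d,d)$ which, outside $\Sigma$, induces the trivial connection on $\xi$
and a basic connection on $\nu$. Its Chern forms are those of $\nabla$, and the
claim follows.

Moreover $c_2(\nabla)$ vanishes outside $\Sigma$, and it represents the Euler
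class of $P$ localised by the section $X$. Since $X$ is complex linear and
invertible on each fibre, this is the Thom class.

For the second connection, take a $(1,0)$-form $\theta$ on $V\setminus Z$ which
vanishes on horizontal vectors and satisfies $\theta(X)=1$. Take a function
$\rho$ equal to $0$ near $Z$ and to $1$ outside $\Sigma$. Let $\nabla'$ be the
direct sum of the connections $p^*\nabla^{L_j}-\lambda_j\rho\theta$. Outside
$\Sigma$ it acts on the local frame $\partial/\partial z_j$ by $-\lambda_j$ in
the direction $X$, and by $-Wh_j=-\lambda_jWh_1$ in the direction $W+(Wh_1)X$.
So it is basic there. Its Chern roots are
\[t_j=x_j-\lambda_j\frac i{2\pi}d(\rho\theta).\]
Hence $t_2-\lambda t_1=x_2-\lambda x_1$. As $l-1\geq r+1$, \eqref{nilpotent} and
\eqref{division} give $\varphi(\nabla')=c_2(\nabla')\wedge G(t_1,t_2)$. Therefore
\[\varphi(\nabla)=c_2(\nabla)\wedge G(t_1,t_2)+
d\Big(\widetilde\varphi(\nabla',\nabla)+
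\widetilde c_2(\nabla,\nabla')\wedge G(t_1,t_2)\Big).\]
Outside $\Sigma$ the $t_j$ lie in $\cI$, so by \eqref{bott} the form in brackets
lies in $\cI^l=0$. The residue is thus the product of the Thom class with the
class of $G(t_1,t_2)$, which is that of $p^*G(x_1,x_2)$.
\end{proof}

For $r=0$ and $\varphi=c_1^2$, this is the classical value
$2+\lambda+\lambda^{-1}$.

\subsection{Counterexamples:}
From now on $B=E^g$ with $E=\C/(\Z+i\Z)$, so that $M$ is projective. A symmetric
integral matrix $A$ defines the integral $(1,1)$-form
\[x_A=\frac i2\sum_{a,b}A_{ab}\,dv_a\wedge d\overline v_b
=\sum_{a,b}A_{ab}\,d\,{\rm Re}\,v_a\wedge d\,{\rm Im}\,v_b.\]
It is the Chern form of a hermitian holomorphic line bundle, and
$\int_Bx_A^g=g!\det A$. If $x_j=x_{A_j}$, condition \eqref{condition} means that
$F\subset\ker(A_2-\lambda A_1)$. In the top degree $l=g+2$, theorem \ref{formula}
gives
\begin{equation}\label{top}
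\Res_{c_1^l}(\xi,Z)\equiv(g+1)!\left(\int_0^\lambda\det(A_2-tA_1)\,dt+
\int_0^{1/\lambda}\det(A_1-tA_2)\,dt\right)
\end{equation}
modulo $\Z$, since $R$ has integral coefficients.

\begin{exemple*}
Take $g=2$, $A_1=I_2$ and
$A_2=J=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. Let
$\lambda=\sqrt2$, and let $F$ be the corresponding eigenline. Then $n=4$ and
$q=2$. The intersection numbers are $x_1^2=2$, $x_1x_2=0$ and $x_2^2=-4$. For
$\varphi=c_1^4$ one has $R=4t_1^2+6t_1t_2+4t_2^2$, so
\[\Res_{c_1^4}(\xi,Z)=-8+3\int_0^{\sqrt2}(2t^2-4)\,dt+
3\int_0^{1/\sqrt2}(2-4t^2)\,dt=-8-6\sqrt2.\]
With $A_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
$A_2=\left(\begin{smallmatrix}0&2\\2&0\end{smallmatrix}\right)$ and $\lambda=2i$,
the same computation gives $-40-30i$.
\end{exemple*}

\begin{theorem}\label{counter}
Let $q+2\leq l\leq\min(n,2q)$. There is a foliation $\xi$ of codimension $q$ on a
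projective manifold of dimension $n$, with smooth singular set, and a component
$Z$ of this set such that $\Res_{c_1^l}(\xi,Z)$ is not rational. In particular
the conjecture fails whenever $2\leq q\leq n-2$.
\end{theorem}
\begin{proof}
Suppose first that $n=l$. Put $k=l-q-1\geq1$ and $m=2q-l\geq0$, so that
$g=l-2=2k+m$. Take
\[A_1=I_{2k}\oplus0_m,\qquad A_2=J^{\oplus k}\oplus I_m,\qquad\lambda=\sqrt2,
\qquad F=\ker(A_2-\lambda A_1).\]
Then $\dim F=k$ and $r=k+m=q-1$, as required. The two determinants in \eqref{top}
are $(t^2-2)^k$ and $(1-2t^2)^k(-t)^m$. Put
$\mu_j=\int_0^1(1-u^2)^ku^jdu$, a positive rational number. The sum of the two
integrals is
\[(-2)^k\sqrt2\,\mu_0+(-1)^m\,2^{-(m+1)/2}\mu_m.\]
The first term is a nonzero rational multiple of $\sqrt2$. The second one is
either rational, or a rational multiple of $\sqrt2$ of smaller absolute value,
because $\mu_m\leq\mu_0$. So the sum is irrational.

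If $n>l$, add to $A_1$ and $A_2$ a zero block of size $n-l$, and let $F$ again be
the whole kernel. The codimension is unchanged. By theorem \ref{formula}, the
residue is the preceding number times the class of $E^{n-l}$.
\end{proof}

\begin{theorem}\label{fields}
Let $\alpha$ be an irrational algebraic number. There is a foliation of a
projective manifold, with $n=q+2$, having a residue
$\Res_{c_1^n}(\xi,Z)\in\C$ which generates the field $\Q(\alpha)$. Moreover
$\alpha$ is a rational linear combination of $1$ and two such residues.
\end{theorem}
\begin{proof}
Let $f$ be the minimal polynomial of $\alpha$. Choose $h\in\Q[t]$ with
$1+f'(\alpha)h(\alpha)=0$, and put $\Phi=t+fh$. Then $\Phi(\alpha)=\alpha$ and
$\Phi'(\alpha)=0$. The polynomial $\Phi$ is not constant, since $\alpha$ is
irrational, so $\Phi'$ has some degree $g\geq2$.

On $\Q[t]/(\Phi')$ let $\epsilon$ be the coefficient of $t^{g-1}$. Let $A_1$ and
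$A_2$ be the matrices of the symmetric bilinear forms $\epsilon(ab)$ and
$\epsilon(tab)$, multiplied by a common denominator. The first form is
nondegenerate, so $\det(A_2-tA_1)=c\,\Phi'(t)$ with $c\in\Q^*$. Let $F$ be a line
in $\ker(A_2-\alpha A_1)$.

For an integer $k\geq1$, use the data $A_1$, $kA_2$, $\lambda=k\alpha$ and $F$.
Then $q=g$ and $n=g+2$. By \eqref{top} the residue is, modulo $\Z$,
\[(g+1)!\,\Big(k^{g+1}c\,\big(\alpha-\Phi(0)\big)+k^{-1}\kappa\Big),\]
where $\kappa\in\Q(\alpha)$ does not depend on $k$. An embedding of $\Q(\alpha)$
into $\C$ other than the inclusion fixes this number for at most one value of
$k$. So the residue generates $\Q(\alpha)$ for all but finitely many $k$. Two
such values of $k$ allow one to eliminate $\kappa$.
\end{proof}

\begin{remark*}
By lemma \ref{boundary}, the rigid classes $\check\varphi(\xi)$ of these examples
are nonzero on the smooth quasiprojective variety $M\setminus S$. Their
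imaginary parts, which correspond to the Borel classes of \cite{Berthomieu}, can
be nonzero too.

The construction cannot go beyond the degree $2q$. Indeed the class of
$(x_2-tx_1)^{l-2}$ is a polynomial in $t$ with rational coefficients, of degree at
most $l-2$. By \eqref{nilpotent} it vanishes to order at least $l-2-r$ at
$\lambda$, hence at every conjugate of $\lambda$. If $\lambda$ is irrational and
$l>2q$, it vanishes identically, and so does the residue.
\end{remark*}

\section{Codimension one:}
\subsection{The cycle $\Gamma$:}\label{cycle}
In this section $q=1$. The foliation is given by an integrable one-form $\omega$
with values in a line bundle $N$. Its zero set is $S$, and $N=\nu$ outside $S$.
The letter $\omega$ also denotes a local expression of this form. By proposition
\ref{formal}, only $\varphi=c_1^3$ remains to be treated.

Fix a $\Q$-linear map $\tau\colon\C\to\Q$ with $\tau(1)=0$. Let
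$\beta\in H^3(U\setminus Z,\C/\Q)$ be the class $\check\varphi(\xi)$ for
$\varphi=c_1^2$, and put $\Gamma=\tau(\partial\beta)$. By lemma \ref{boundary}
and property (iii), it suffices to prove, for every $\tau$, that
\begin{equation}\label{goal}
c_1(N)\cap\Gamma=0\qquad\text{in }H_{2n-6}(Z,\C).
\end{equation}

The class $\Gamma$ is defined for any foliation of codimension one, as a locally
finite cycle on the singular set. By lemma \ref{boundary} in dimension two,
\[\Gamma=\sum_Y\tau(b_Y)[Y],\]
where $Y$ runs over the components of codimension two, and $b_Y$ is the
$c_1^2$-residue on a general transverse surface. It has the following properties.
\begin{itemize}
\item[(a)] Its class in $H^4$ of the ambient manifold is zero, since it comes
from the connecting map. So its product with a compact divisor $A$ vanishes in
the homology of $A$.
\item[(b)] Let $\pi$ be a proper modification which is an isomorphism outside an
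analytic set $S'\supset S$. Then $\pi_*$ maps the cycle of the transformed
foliation to $\Gamma$, in the locally finite homology of $S'$. Indeed the two
classes $\beta$ agree outside $S'$.
\item[(c)] $\tau(b_Y)=0$ if $\omega=u\,df$ near a general point of $Y$, with $u$
a unit. Indeed the trivial connection for which $df$ is parallel is basic.
\end{itemize}

\subsection{Reduced points and symbols:}\label{symbols}
\begin{definition}
A singular point is \emph{reduced} if, in suitable coordinates and up to a unit,
$\omega$ is a form in two variables of the following kind: the linear part of the
dual vector field has a nonzero eigenvalue, and the ratio of its eigenvalues is
not a positive rational number.
\end{definition}

Suppose that the singular set is smooth of codimension two at some point. This
point is reduced as soon as the restriction of $\omega$ to a transverse surface
has a linear part of this kind. If $d\omega\neq0$ at the point, this is Kupka's
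theorem \cite{Kupka}. Otherwise the linear part is nondegenerate, so the two
transverse coefficients of $\omega$ generate the ideal of the singular set. This
provides $n-2$ vector fields tangent to the foliation, whose flows trivialise it.
It follows that if an irreducible component has one reduced point, then its
points are reduced outside a proper analytic subset.

Let $Y$ be a connected manifold of reduced points. A reduced plane singularity
has exactly two formal separatrices, and they are smooth \cite{Brunella}. So at
each point of $Y$ there are two formal invariant hypersurfaces $D$. The pairs
formed by a point and such a hypersurface make up a double covering of $Y$, whose
connected components $C$ will be called \emph{flags}. Along a flag, the functions
on $D$ are series in $\cO_C[[x]]$, where $x$ is a local equation of $Y$ in $D$.
Denote by $\ell$ the normal bundle of $Y$ in $D$.

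There is a unique meromorphic one-form $\eta$ on $D$ such that
$d\omega=\eta\wedge\omega$ at the points of $D$. It is closed because $\omega$ is
integrable, and it becomes $\eta+du/u$ when $\omega$ is replaced by $u\omega$.
Integrating term by term, one has locally
\begin{equation}\label{primitive}
\eta=v\,\frac{dx}x+dH,\qquad H\in\cO_C((x)),
\end{equation}
where $v=v_C$ is a constant.

For the linear part $x\,dy-\mu y\,dx$, the two values of $v$ are $1+\mu$ and
$1+\mu^{-1}$, and $b_Y=2+\mu+\mu^{-1}$. For a saddle-node with formal normal form
$x^{k+1}dy-y(1+\mu x^k)dx$, they are $k+1+\mu$ and $1$, and $b_Y=2k+2+\mu$ (see
\cite{Brunella}, chapter 3). In both cases
\begin{equation}\label{index}
\tau(b_Y)[Y]=\sum_{C\to Y}\tau(v_C)[C].
\end{equation}

Choose data $(\omega_i,x_i,H_i)$ as in \eqref{primitive} on a good cover of $C$.
On the overlaps, the expressions
\[\log(\omega_i/\omega_j)-v\log(x_i/x_j)-H_i+H_j\]
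are constants. They form a \v Cech cochain which trivialises
$c_1(N)-v\,c_1(\ell)$ over $C$, canonically. Suppose now that $C$ is the
complement of an analytic set in a manifold $\overline C$, to which $N$ and
$\ell$ extend. The trivialisation gives a class in $H^2(\overline C,C;\C)$. In
other words, it attaches a number $w_P$ to each component $P$ of codimension one
of $\overline C\setminus C$, and
\begin{equation}\label{chern}
c_1(N)=v\,c_1(\ell)+\sum_Pw_P[P]\qquad\text{in }H^2(\overline C,\C).
\end{equation}
The number $w_P$ can be computed on a small disc transverse to $P$. Twisting the
extension of $N$ by $kP$ adds $k$ to it, and changing the extension of $\ell$
adds an integral multiple of $v$.

\begin{definition}
The symbol of two complex numbers is $\{v,w\}=\tau(v)w-v\,\tau(w)$.
\end{definition}
It is $\Q$-bilinear and alternating, and $\{v,1\}=\tau(v)$. In particular
$\{v,w_P\}$ does not depend on the extension of $\ell$.

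\begin{lemma}\label{symbol}
If $\overline C$ is compact, then $\tau(v)\,c_1(N)=\sum_P\{v,w_P\}[P]$ in
$H^2(\overline C,\C)$.
\end{lemma}
\begin{proof}
The classes $c_1(N)$, $c_1(\ell)$ and $[P]$ are rational. Applying $\tau$ to the
coefficients in \eqref{chern} gives
$0=\tau(v)c_1(\ell)+\sum_P\tau(w_P)[P]$. Multiply this by $v$, and subtract it
from $\tau(v)$ times \eqref{chern}.
\end{proof}

All this still applies when $\omega$ is multiplied by the equation of a divisor
which meets $D$ only along $Y$, and $N$ is twisted by this divisor. The constant
$v$ then changes by an integer.

\subsection{A reciprocity law on threefolds:}\label{reciprocity}
Cano's theorem \cite{Cano} is the following. Given a foliation of codimension one
on a germ of threefold along a compact analytic set, there is a finite
composition of blowing-ups with smooth centres after which all singularities are
simple.

Only the following description of simple singularities \cite{CanoCerveau},
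\cite{Cano} is needed. The singular set is a curve, and its points are reduced,
apart from isolated \emph{triple points}. At a triple point there are formal
coordinates in which the singular set is the union of the three axes, and the
invariant surfaces are the three coordinate planes. Each plane is transversely
formal along the two axes which it contains: along such an axis, it is the graph
of a series $\sum_ih_i(s)x^i$ with all the $h_i$ holomorphic on a common disc.

So the flags extend across the triple points as smooth curves, and $\ell$ extends
with them. A point $p$ of a flag over a triple point consists of a plane $D$ and
an axis in $D$. Let $p'$ be the point formed by the same plane and its other
axis, and let $v_p$ be the constant of the flag through $p$. If the two axes are
$x=0$ and $s=0$, integration term by term gives
$\eta=v_p\,dx/x+v_{p'}\,ds/s+dH$, with $H$ meromorphic along both axes. Hence
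\begin{equation}\label{swap}
w_p=v_{p'}\qquad\text{and}\qquad w_{p'}=v_p.
\end{equation}

Now let $T$ be a germ of threefold along a nowhere dense compact analytic set
$K$, and $\omega$ an integrable one-form on $T$ with values in a line bundle $N$.
The form may vanish along divisors contained in $K$. Assume that its zeros outside
$K$ form a curve, and that at each of these zeros, either $\omega$ is reduced or
$\omega=u\,df$ with $u$ a unit.

After shrinking $T$, this curve is a union of punctured discs centred on $K$.
Define $\Gamma=\tau(\partial\beta)$ from the class $\beta$ on the complement of
$K$ and of these discs. It is the sum of a combination of the discs and of a
class $\Gamma_K\in H_2(K,\Q)$. Each flag $C$ over a disc of reduced points is a
punctured disc. Let $w_C$ be the number attached to its puncture.

\begin{proposition}\label{law}
$\displaystyle N\cdot\Gamma_K+\sum_C\{v_C,w_C\}=0$.
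\end{proposition}
\begin{proof}
Let $\pi\colon T_1\to T$ be given by Cano's theorem, and let $N_1$ be the normal
line bundle of the transformed foliation. After shrinking $T$, every exceptional
divisor either is compact and lies over $K$, or maps onto a disc not contained in
$K$. Every flag of $T_1$ is a compact curve, or a disc which meets $\pi^{-1}(K)$
at its centre.

Write the divisor of zeros of $\pi^*\omega$ as $A+A'$, where $A$ is compact and
$A'$ has no compact component. Put
\[L=N_1(A')=\pi^*N(-A).\]
The components of $A'$ are exceptional, and they are invariant. Indeed, where
$\omega=u\,df$, a divisor along which $\pi^*df$ vanishes lies in a level set of
$f$. Over a disc of reduced points, every exceptional divisor is invariant. This
follows by induction, because each centre is either a curve of reduced points or
is generically contained in a leaf.

Say that a flag of $T_1$ is of the second kind if its surface $D$ is a noncompact
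exceptional divisor, and of the first kind otherwise. By \eqref{index}, the cycle
of the transformed foliation is
\[\Gamma_1=\sum_C\tau(v_C)[C]=\Gamma'_c+\Gamma'_d+\Gamma''_c+\Gamma''_d.\]
Here one or two primes indicate the kind, and $c$ and $d$ stand for compact flags
and discs. Properties (a) and (b) of \S\ref{cycle} give
\begin{equation}\label{ab}
A\cdot\Gamma_1=0,\qquad\qquad N\cdot\Gamma_K=\pi^*N\cdot(\Gamma'_c+\Gamma''_c).
\end{equation}

\emph{Flags of the first kind.} Their surfaces meet $A'$ only along singular
curves. So \S\ref{symbols} and \eqref{swap} apply to them with the line bundle
$L$. Denote the resulting numbers by $v^L$ and $w^L$. One has
$\tau(v^L)=\tau(v)$. The involution $p\mapsto p'$ preserves the kind. By
\eqref{swap}, the symbols $\{v^L_p,w^L_p\}$ at the triple points cancel in pairs.
Applying lemma \ref{symbol} to the compact flags, one obtains
\[L\cdot\Gamma'_c+\sum_{C\text{ a disc}}\{v^L_C,w^L_C\}=0.\]
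On a disc $C$, the bundles $L$ and $\pi^*N$ agree away from the centre. Passing
from $L$ to $\pi^*N$ keeps $v$ and adds $A\cdot C$ to $w$.

There are two possibilities for the surface $D$ of such a disc. It may be the
strict transform of a level set of $f$, where $\omega=u\,df$. Then $\eta=du/u$,
so $v^L_C=0$ and the symbol vanishes. Otherwise it is the strict transform of a
separatrix along a disc of reduced points of $T$. Away from the centre of the
disc, $\pi$ maps it isomorphically onto this separatrix, so the symbol for
$\pi^*N$ is the one of the statement. Each flag of $T$ occurs once in this way.
Denoting by $\sigma$ the sum of the symbols in the statement, one gets
\begin{equation}\label{first}
L\cdot\Gamma'_c=-\sigma+A\cdot\Gamma'_d.
\end{equation}

\emph{Flags of the second kind.} Let $D$ be a noncompact invariant exceptional
divisor. Let $\gamma=\gamma_c+\gamma_d$ be the part of $\Gamma_1$ coming from the
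flags with surface $D$. On $D$, the forms $\eta$ define a flat meromorphic
connection, so $c_1(N_1\vert_D)=\sum_Cv_C[C]$. Intersect this with a compact
curve of $D$ and apply $\tau$. It follows that $\gamma$ has intersection number
zero with every compact curve of $D$. In particular $A\cdot\gamma=0$.

Since $\pi(D)$ is a disc, $\pi$ contracts the compact curves of $D$, so
$\pi^*N\cdot\gamma_c=0$. Thus $L\cdot\gamma_c=-A\cdot\gamma_c=A\cdot\gamma_d$.
Summing over $D$,
\begin{equation}\label{second}
L\cdot\Gamma''_c=A\cdot\Gamma''_d.
\end{equation}
Finally \eqref{ab}, \eqref{first} and \eqref{second} give
\[N\cdot\Gamma_K=(L+A)\cdot(\Gamma'_c+\Gamma''_c)=-\sigma+A\cdot\Gamma_1=-\sigma.
\qedhere\]
\end{proof}

\subsection{Rationality in any dimension:}
No reduction of singularities is needed in dimensions greater than three. It is
enough to reduce the foliation in codimension two, and to apply proposition
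\ref{law} to slices. Below, a \emph{model} is a proper modification
$\pi\colon\widetilde U\to U$ with $\widetilde U$ smooth, which is an isomorphism
over $U\setminus Z$. The objects attached to the transformed foliation carry a
tilde.

\begin{lemma}\label{slice}
Let $\pi$ be a model. On a coordinate ball of $U$, let $s$ be a general linear
map to $\C^{n-3}$. Then a general fibre $T$ of $s\circ\pi$ is a smooth threefold,
and $\pi$ contracts to a point every divisor of $T$ along which
$\widetilde\omega\vert_T$ vanishes.
\end{lemma}
\begin{proof}
Smoothness follows from Sard's theorem. A divisor of zeros on the general fibre
comes from a divisor $D$ of zeros of
$\widetilde\omega\wedge\pi^*(ds_1\wedge\dots\wedge ds_{n-3})$. At a given point
of $U\setminus Z$, the vanishing of this form is a condition of codimension three
on $s$. So for general $s$, the divisor $D$ lies over $Z$. If
$\dim\pi(D)=n-2$, then $d\pi$ has rank at least $n-2$ at a general point of $D$,
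and the form does not vanish there for general $s$. Hence $\dim\pi(D)\leq n-3$,
and $\pi(D)$ meets a general fibre of $s$ in a discrete set.
\end{proof}

\begin{lemma}\label{generic}
There are a model $\pi$ and an analytic set $W\subset Z$ of dimension at most
$n-3$, such that all singular points of $\widetilde\omega$ outside $\pi^{-1}(W)$
are reduced.
\end{lemma}
\begin{proof}
Call a component of the singular set of a model \emph{horizontal} if its image in
$Z$ has dimension $n-2$. Blow up the horizontal components which have no reduced
point, desingularise the result without changing its smooth part, and repeat. It
suffices to show that this process stops. Indeed, one can then take for $W$ the
image of the other components and of the nonreduced points of the horizontal
ones.

Suppose that it does not stop. Then there is an infinite sequence
$Y_0,Y_1,\dots$ of horizontal components without reduced points, in the
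successive models, each one generically finite over the preceding one. Near a
general point of $Y_0$, choose $s$ and a fibre as in lemma \ref{slice},
simultaneously for this countable family of models, and generically transverse to
all the $Y_k$. This gives threefolds $T_k$ and curves $Y_k\cap T_k$. At the
general points of $Y_k\cap T_k$, the map $T_{k+1}\to T_k$ is the blowing-up of
this curve.

By lemma \ref{slice}, the restricted form has no divisor of zeros through these
points. By the criterion of \S\ref{symbols}, they are singular points of the
foliation of $T_k$ which are not reduced. A reduction of singularities of the
germ of $T_0$ at a point of $Y_0$ must therefore blow up, in turn, branches of
all these curves. This contradicts the finiteness in Cano's theorem.
\end{proof}

\begin{theorem}\label{codimone}
The Baum-Bott conjecture holds for foliations of codimension one, on complex
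manifolds of any dimension.
\end{theorem}
\begin{proof}
It remains to prove \eqref{goal}. Take $\pi$ and $W$ from lemma \ref{generic}.
The bundles $\pi^*N$ and $\widetilde N$ differ by a compact divisor. So
properties (a) and (b) give
\[c_1(N)\cap\Gamma=\pi_*\big(c_1(\widetilde N)\cap\widetilde\Gamma\big).\]
Let $C$ run over the flags of the singular set outside $\pi^{-1}(W)$. The tangent
hyperplanes of the separatrices are given by the two eigenlines of the transverse
linear part of $\widetilde\omega$. Hence $C$, mapped by the tangent spaces of $Y$
and $D$, has an analytic closure in a bundle of flags of subspaces of
$T\widetilde U$. Desingularising this closure gives a compact manifold
$\overline C\to\widetilde U$ to which $\ell$ extends. By \eqref{index},
\[\widetilde\Gamma=\Gamma_W+\sum_C\tau(v_C)[\overline C],\]
where $\Gamma_W$ is a cycle supported in $\pi^{-1}(W)$. By lemma \ref{symbol},
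$c_1(N)\cap\Gamma$ is then the image of the class
\[\Theta=\pi_*\Big(c_1(\widetilde N)\cap\Gamma_W+
\sum_C\sum_{P\subset\overline C\setminus C}\{v_C,w_P\}[P]\Big)
\in H_{2n-6}(W,\C).\]
This group is freely generated by the components of $W$ of dimension $n-3$.

Fix such a component. Choose a slice $T$ as in lemma \ref{slice}, through a
general point $z$ of it, and replace $T$ by its germ along $K=\pi^{-1}(z)$. By
Sard's theorem one may assume that $T$ is transverse to the singular set outside
$K$, and to the manifolds $\overline C$ and their divisors $P$.

The form $\widetilde\omega\vert_T$ satisfies the hypotheses of proposition
\ref{law}. Indeed its zeros outside $K$ form a curve, by lemma \ref{slice}. Those
which lie on the singular set of $\widetilde\omega$ are reduced, by
transversality. At the other ones $\widetilde\omega=u\,df$, by the Frobenius
theorem. These contribute neither to the cycle, by (c), nor to the symbols, since
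$v=0$.

The class $\beta$ and the trivialisations of \S\ref{symbols} are compatible with
restriction to $T$. So $\Gamma_K$ is the intersection of $\Gamma_W$ with $T$, and
the flags of $T$ are the discs which $T$ cuts on the $\overline C$ across the
divisors $P$. The coefficient of the chosen component in $\Theta$ is therefore
the left hand side of proposition \ref{law}, which is zero. Thus $\Theta=0$, and
\eqref{goal} follows.
\end{proof}

\end{document}
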